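\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}

\title[Luttinger liquid spectrum for convex repulsion]{The Luttinger liquid spectrum of one-dimensional quantum gases with convex repulsion}
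\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haldane predicted in 1981 that the low-energy excitations of a one-dimensional quantum fluid are free phonons and quantized currents, with parameters fixed by the equation of state. We prove this description of the spectrum, at fixed particle number, for continuum gases with a convex and strongly repulsive pair potential. The class contains $g/r^{p}$ for all $g>0$ and $p>2$, and the density is arbitrary. We also show that the ground state energy is a $C^2$ function of the density and that density fluctuations are Gaussian. Neither integrability nor a small parameter is used. The proof treats the ground state as a stochastic control problem whose Pontryagin system is displacement monotone, and adapts a dimension-free stability argument which Jackson and Tangpi developed for mean field games.
\end{abstract}

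\maketitle
\tableofcontents

\section{Introduction}

Consider $N$ bosons on a circle of length $L$, governed by the Hamiltonian
\begin{equation}\label{ham}
\mathbf H=-\frac12\sum_{j=1}^N\partial_{x_j}^2+V(x),\qquad V(x)=\sum_{j=1}^N\sum_{d\ge1}v(x_{j+d}-x_j).
\end{equation}
Here the positions are listed in increasing order and extended by $x_{j+N}=x_j+L$, so that each pair interacts through all of its periodic images. The example to keep in mind is the dipolar gas, $v(r)=g/r^3$. Let $E_0$ be the ground state energy. We are interested in the spectrum just above $E_0$ in the thermodynamic limit $N\to\infty$, $L/N\to\ell=1/\rho$, with $v$ fixed.

Haldane's Luttinger liquid conjecture \cite{Hal1,Hal2} says that this spectrum is universal. The low-lying states should be labelled by a winding number $J\in\Z$ and by phonon occupation numbers $m=(m_k)_{k\in\Z\setminus\{0\}}$, and their energy and momentum should be
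\begin{equation}\label{haldane}
E=E_0+\frac{2\pi c_s}{L}\Big(KJ^2+\sum_k|k|m_k+o(1)\Big),\qquad P=\frac{2\pi}{L}\Big(JN+\sum_k k\,m_k\Big).
\end{equation}
Moreover, if $e(\ell)=\lim E_0/N$, then the speed of sound and the Luttinger parameter should be
\begin{equation}\label{relations}
c_s=\ell\sqrt{e''(\ell)},\qquad K=\pi\rho/c_s.
\end{equation}
This picture underlies the physics of one-dimensional quantum fluids; see the survey \cite{CCGOR}, and \cite{CODC} for numerical evidence in the dipolar case. Rigorous results have relied on exact solvability or on weak coupling.

\subsection{Our results}
We assume that $v$ is convex, blows up like a power $r^{-p_0}$ with $p_0>2$, and decays like an integrable power (Assumption \ref{ass}). For every such $v$ and every density we prove the following.

\smallskip\noindent\textbf{The equation of state.} The function $e$ is $C^2$ and $e''>0$ (Theorem \ref{thm:eos}). In particular \eqref{relations} makes sense.

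\smallskip\noindent\textbf{Sound.} A displacement wave of small wave number $q$ has its spectral weight concentrated at the frequency $c_s|q|$. This holds however the limits $q\to0$ and $L\to\infty$ are combined (Theorem \ref{thm:sound}).

\smallskip\noindent\textbf{The spectrum.} Formula \eqref{haldane} lists all eigenstates with $E-E_0=O(1/L)$, with the correct multiplicities (Theorem \ref{thm:main}). This is our main result. The Fourier modes of the density are asymptotically independent Gaussians of variance $K|k|$ (Corollary \ref{cor}). The same statements hold for spinless fermions, with the usual parity rule for $J$.

\smallskip
Haldane's theory also predicts the cost of changing the particle number and the decay exponent of the one-body density matrix. We do not prove these two predictions.

\subsection{Comparison with the literature}
The spectrum \eqref{haldane} was abstracted from solvable models, among them the Luttinger model \cite{ML}, the Lieb--Liniger gas \cite{Lieb} and the $1/r^2$ gas \cite{Suth}. See \cite{Koz} for a rigorous Bethe ansatz analysis. For non-solvable fermionic models, renormalization group methods give anomalous exponents and Haldane's relations when the interaction is sufficiently weak \cite{BGPS,BFM}. For bosons, the excitation spectrum is understood in the mean field and Gross--Pitaevskii regimes \cite{Seir,BBCS}, where the potential is scaled with $N$. Phonon dispersion at fixed density and fixed potential is posed as a conjecture in \cite{CDZ}. We know of no earlier proof of \eqref{haldane} for a non-integrable gas at arbitrary coupling.

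Brascamp and Lieb \cite{BL75} exploited the log-concavity of ordered world lines in their work on the one-dimensional plasma. Spohn \cite{Spohn} explained bosonization as the Gaussian fluctuation theory of the surface formed by these lines. For lattice surfaces with uniformly convex potentials, Gaussian scaling limits are due to Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS}, uniqueness of the Gibbs state by coupling to Funaki and Spohn \cite{FS}, and $C^2$ regularity of the surface tension to Armstrong and Wu \cite{AW}. From \cite{NS} we take the idea that fluctuations are governed by a homogenization problem. Those theorems do not apply to \eqref{ham}, where time is continuous, the range is infinite and $v''$ is bounded neither above nor away from zero. Also, a scaling limit for correlations does not by itself exclude further low-lying states.

Our method comes from mean field games. Jackson and Tangpi \cite{JT} combined displacement monotonicity with the monotonicity method for forward-backward equations \cite{HP,PW} to obtain stability estimates independent of the number of players. See \cite{CJR,CZ} for later work on large displacement monotone games. A link between the $1/r^2$ gas and $N$-player games appears in \cite{CCP}, and the use of stochastic control to prove convexity inequalities goes back to Borell \cite{Bor}.

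\subsection{Proof strategy and the role of displacement monotonicity}
The number $E_0$ is the value of the ergodic control problem with dynamics $dX_j=\alpha_jdt+dW_j$ and running cost $\frac12|\alpha|^2+V(X)$. Its Pontryagin system is
\begin{equation}\label{pont}
dX_j=-Y_j\,dt+dW_j,\qquad dY_j=-\partial_jV(X)\,dt+dM_j,
\end{equation}
where $M$ is a martingale. For two ordered configurations on the same circle, convexity of $v$ gives
\[
\sum_j\big(\partial_jV(x)-\partial_jV(\wt x)\big)(x_j-\wt x_j)\ge0 .
\]
This is displacement monotonicity, tested on the order-preserving coupling of two empirical measures. As in \cite{JT}, we drive two solutions of \eqref{pont} by the same Brownian motions and follow the process $\sum_j\Delta X_j\Delta Y_j$. Neighbors interact with strength of order one, so there are no independent mean field copies to compare with. We make three other comparisons.
\begin{enumerate}
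\item Comparing a large ring with a smaller one shows that the gaps between particles converge strongly, as functions of the noise.
\item Comparing two densities identifies $e''$ with the value of a quadratic cell problem.
\item Comparing infinitesimally close initial conditions shows that the linearized flow minimizes a quadratic energy among \emph{adapted} processes. This problem homogenizes, with the same cell problem, and so each Fourier mode is an approximate eigenfunction.
\end{enumerate}
The Fock space structure follows from (3) and the product rule. An isoperimetric argument then shows that there are no other low-lying states.

\subsection{Outline of the paper}
Section \ref{sec:results} sets up the model and states the results, which are proved in Section \ref{sec:proofs}. Section \ref{sec:fermi} treats fermions. The appendix contains the a priori estimates on the ground state.

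\section{Preliminaries and main results}\label{sec:results}

\subsection{Some general notations}
We take $N\ge4$ and write $\ell_N=L/N$. All limits are taken as $N\to\infty$, possibly along a subsequence, with $\ell_N\to\ell=1/\rho\in(0,\infty)$. Constants $C$ depend only on $v$ and on a compact subset of $(0,\infty)$ containing the spacings under consideration, unless a subscript says otherwise. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Vectors in $\mathbb C^N$ are indexed by $I_N=\Z\cap(-N/2,N/2]$ and extended periodically. An occupation sequence $m$ is a finitely supported family of nonnegative integers indexed by $\Z\setminus\{0\}$.

\subsection{The gas in Lagrangian coordinates}\label{sub:lagr}
The following condition is in force throughout.

\begin{assumption}[Convex repulsion]\label{ass}
The function $v$ is smooth on $(0,\infty)$ and tends to $0$ at infinity. There are $p_0>2$ and $p_1>1$ such that $r^{p_0+2}v''(r)$ on $(0,1]$ and $r^{p_1+2}v''(r)$ on $[1,\infty)$ are bounded above and below by positive constants.
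\end{assumption}

Put $p=\min(p_0,p_1)$. By integration, $v$ is positive and decreasing, $v(r)\ge r^{-p_0}/C$ on $(0,1]$, and
\begin{equation}\label{vbounds}
|v^{(n)}(r)|\le C(r^{-p_0-n}+r^{-p_1-n})\quad(n=0,1,2),\qquad \frac1{v''(r)}\le C(1+r)^{p_1+2},\qquad v(r/2)\le Cv(r).
\end{equation}
All Hamiltonians are Friedrichs extensions from smooth functions supported away from collisions.

Write $x_j=\bar x+j\ell_N+\phi_j$, where $\phi$ belongs to the open simplex
\[
\cD=\Big\{\phi\in\R^N:\ \sum_{j\in I_N}\phi_j=0,\quad r_j:=\ell_N+\phi_{j+1}-\phi_j>0\text{ for all }j\Big\}.
\]
Set $R_{j,d}=x_{j+d}-x_j=r_j+\dots+r_{j+d-1}$. Functions on $\cD$ are extended to be constant in the direction $(1,\dots,1)$. Let $H=-\frac12\sum_j\partial_{\phi_j}^2+V$, acting on $L^2(\cD)$. It has compact resolvent and commutes with the shift $(S\phi)_j=\phi_{j+1}$.

A bosonic wave function is a function of $(\bar x,\phi)$ which is invariant under the relabelling $(\bar x,\phi)\mapsto(\bar x+\ell_N,S\phi)$. Those of momentum $P=2\pi n/L$ have the form $\e^{\ii P\bar x}f(\phi)$. Hence, on this momentum sector, $\mathbf H$ is unitarily equivalent to
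\begin{equation}\label{sector}
\frac{P^2}{2N}+H\qquad\text{on}\qquad\{f\in L^2(\cD): f\circ S=\e^{-2\pi\ii n/N}f\}.
\end{equation}
The normalized positive ground state $\psi$ of $H$ is unique, so it is $S$-invariant and its eigenvalue is $E_0$. We set
\[
\mu=\psi^2d\phi,\qquad u=-\log\psi,\qquad e_N(\ell_N)=E_0/N .
\]
In the ground state of $\mathbf H$, the variable $\bar x$ is uniform on the circle and independent of $\phi\sim\mu$. For $k\in I_N\setminus\{0\}$ define
\[
\kappa=\frac{2\pi k}N,\qquad \hat\phi_k=N^{-1/2}\sum_{j\in I_N}\e^{\ii\kappa j}\phi_j ,
\]
and let $\nu_k$ be the spectral measure of $H-E_0$ at the vector $\hat\phi_k\psi$.

\subsection{Probabilistic setup}
We realize all the rings on the canonical space of independent two-sided Brownian motions $(W_j)_{j\in\Z}$. The $\sigma$-algebra $\cF_t$ is generated by their increments before time $t$. The shifts
\[
(\theta_{j,t}W)_l(s)=W_{l+j}(s+t)-W_{l+j}(t)
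\]
preserve the measure, and $\theta_{1,0}$ is ergodic. The cyclic shifts $\theta^N_{j,t}$ are defined in the same way, except that labels in $I_N$ are shifted modulo $N$ and the other labels are fixed. For fixed $j$ and large $N$, the two shifts agree on any given function of finitely many $W_l$. Therefore, for $1<q<\infty$,
\begin{equation}\label{shiftconv}
Z^N\to Z\text{ in }L^q\quad\Longrightarrow\quad Z^N\circ\theta^N_{j,t}\to Z\circ\theta_{j,t}\text{ in }L^q,
\end{equation}
and the same is true for weak convergence.

\subsection{Main results}

\begin{theorem}\label{thm:eos}
For every $\ell>0$ the limit $e(\ell)=\lim e_N(\ell_N)$ exists. The function $e$ is of class $C^2$ on $(0,\infty)$, and $e''>0$.
\end{theorem}

We put $c=\sqrt{e''(\ell)}$, so that \eqref{relations} reads $c_s=c\ell$ and $K=\pi\rho^2/c$. The next theorem says that the single-mode approximation of Feynman \cite{Fey}, applied to the displacement field, is exact at long wavelengths.

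\begin{theorem}\label{thm:sound}
Let $k=k_N\ge1$ be such that $\kappa=2\pi k/N\to0$. Then the images under $\omega\mapsto\omega/\kappa$ of the two measures $2\omega\,\nu_k(d\omega)$ and $2c\kappa\,\nu_k(d\omega)$ both converge weakly to $\delta_c$.
\end{theorem}

Weak convergence here is tested against bounded continuous functions. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\Lambda>0$ not be of the form $KJ^2+\sum_k|k|m_k$. For all large $N$, the spectral subspace of $\mathbf H$ below $E_0+2\pi c_s\Lambda/L$ has an orthonormal basis of joint eigenvectors of energy and momentum, indexed by the pairs $(J,m)$ with $KJ^2+\sum_k|k|m_k<\Lambda$. The energy and momentum of the vector $(J,m)$ are given by \eqref{haldane}, with $c_s$ and $K$ as in \eqref{relations}.
\end{theorem}

In particular, the spectral gap of $\mathbf H$ is asymptotic to $2\pi c_s\min(1,K)/L$.

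\begin{corollary}\label{cor}
In the ground state, the density modes $\sum_{j=1}^N\e^{2\pi\ii kx_j/L}$, $k\ge1$, converge in finite-dimensional distributions, and with all moments, to independent rotation-invariant complex Gaussian variables of variance $Kk$. Moreover, as $j\to\infty$ with $j\le N/2$,
\[
\Var_\mu\big(\rho\,(x_j-x_0)\big)=\Big(\frac K{\pi^2}+o(1)\Big)\log j .
\]
\end{corollary}

\begin{remark}
The condition $p_0>2$ gives the gaps negative moments of all orders. This removes all boundary terms from the computations below. Gases with a soft core are not covered.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The stochastic maximum principle}
We begin with the a priori estimates, which are proved in the appendix.

\begin{lemma}\label{lem:apriori}
The function $u$ is smooth and convex on $\cD$ and tends to $+\infty$ at its boundary. In addition:
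\begin{enumerate}
\item[(i)] $0\le e_N(\ell)\le C_0\ell^{-2}+\sum_{d\ge1}v(d\ell/2)$ for all $\ell>0$, with $C_0$ universal.
\item[(ii)] Under $\mu$, for $q<\infty$ and $n=0,1,2$,
\[
\|r_j\|_q+\|1/r_j\|_q+\|1/v''(r_j)\|_q\le C_q,\qquad\|v^{(n)}(R_{j,d})\|_q\le C_q\,d^{-p-n}.
\]
\item[(iii)] For fixed $N$, the derivatives of $u$ of orders $1,2,3$ belong to $L^q(\mu)$ for all $q<\infty$.
\end{enumerate}
\end{lemma}

Let $A=\nabla^2u\ge0$ and $\cL=\frac12\sum_j\partial_j^2-\nabla u\cdot\nabla$. The equation $H\psi=E_0\psi$ and its first two derivatives read
\begin{equation}\label{hjb}
\cL u=E_0-V-\tfrac12|\nabla u|^2,\qquad\cL\nabla u=-\nabla V,\qquad\cL A=A^2-\nabla^2V.
\end{equation}
With $\overline W=N^{-1}\sum_{l\in I_N}W_l$, consider the equation
\begin{equation}\label{sde}
d\phi_j=-\partial_ju(\phi)\,dt+dW_j-d\overline W,\qquad j\in I_N .
\end{equation}
Its linearized flow $U_t$ solves $\dot U=-A(\phi(t))U$, $U_0=I$, and is a contraction. For a $\mathbb C^N$-valued absolutely continuous process $\xi$, put
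\[
\Gamma_t(\xi)=|\dot\xi|^2+\langle\xi,\nabla^2V(\phi(t))\xi\rangle=\sum_{j\in I_N}\Big(|\dot\xi_j|^2+\sum_{d\ge1}v''(R_{j,d})|\xi_{j+d}-\xi_j|^2\Big).
\]

\begin{lemma}\label{lem:smp}
\begin{enumerate}
\item[(i)] Equation \eqref{sde} has a global strong solution in $\cD$ from every starting point. Its semigroup is $P_t=\psi^{-1}\e^{-t(H-E_0)}\psi$, with Dirichlet form $\frac12\int|\nabla F|^2d\mu$. For Lipschitz $F\in C^1$ we have $\nabla P_tF(\phi)=\E_\phi[U_t^\top\nabla F(\phi(t))]$.
\item[(ii)] For $\phi\in\cD$ and $w\in\mathbb C^N$,
\begin{equation}\label{lower}
\E_\phi\int_0^\infty\Gamma_t(Uw)\,dt\le\langle w,A(\phi)w\rangle .
\end{equation}
\item[(iii)] There is a unique adapted solution $(\phi(t))_{t\in\R}$ of \eqref{sde}. It has marginal $\mu$ and satisfies $\phi_j(t)=\phi_0(0)\circ\theta^N_{j,t}$. The processes
\[
X_j(t)=j\ell_N+\phi_j(t)-\phi_0(0)+\overline W(t),\qquad Y_j(t)=\partial_ju(\phi(t)),\qquad t\ge0,
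\]
satisfy \eqref{pont} for $j\in I_N$, and $\|Y_j\|_2\le C$.
\item[(iv)] Along this solution, if $\xi$ is bounded and adapted and $\E\int_0^T|\dot\xi|^2dt<\infty$, then
\begin{equation}\label{square}
\E\langle\xi,A\xi\rangle\Big|_0^T=\E\int_0^T\big(|\dot\xi+A\xi|^2-\Gamma_t(\xi)\big)dt .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cL u\le E_0$ and $u\to\infty$ at the boundary, solutions do not leave $\cD$. The formula for $P_t$ is the usual ground state transformation, obtained from the Girsanov and Feynman--Kac formulas. Two solutions driven by the same noise have nonincreasing distance because $u$ is convex. So we may differentiate under the expectation, which proves (i).

By It\^o's formula and \eqref{hjb}, the process $\langle\xi,A\xi\rangle-\int_0^\cdot(|\dot\xi+A\xi|^2-\Gamma_t(\xi))dt$ is a local martingale. For $\xi=Uw$ it is nonnegative, and Fatou's lemma gives (ii).

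On the hyperplane $\sum_jw_j=0$ we have $\nabla^2V\ge\varepsilon_N^2$ for some $\varepsilon_N>0$, because $r_j\le L$. There $\Gamma_t(\xi)\ge-\varepsilon_N\frac d{dt}|\xi|^2$, and (ii) gives $A\ge\varepsilon_N$. Thus the flow of \eqref{sde} contracts exponentially on the bounded set $\cD$. Sending the starting time to $-\infty$ yields the unique solution on $\R$, and equivariance follows from uniqueness. The equation for $Y$ is the second identity in \eqref{hjb}, and $N\E Y_0^2=\int|\nabla\psi|^2\le2E_0$. Under the hypotheses of (iv), the local martingale above is a martingale by Lemma \ref{lem:apriori}(iii).
\end{proof}

From now on $\phi(t)$ is the stationary solution. We omit the time argument when it is $0$.

\subsection{Technical lemmas}

\begin{lemma}\label{lem:modes}
Let $1\le k\le N/2$, and let $w$ be a real unit vector in the span of $(\cos\kappa j)_j$ and $(\sin\kappa j)_j$. Then
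\begin{equation}\label{sumrules}
\int2\omega\,d\nu_k=1,\qquad\int\frac{d\nu_k}\omega\le\frac C{\kappa^2},\qquad\E|\hat\phi_k|^2\le\frac C\kappa,\qquad\E\langle w,\nabla u\rangle^2\le C\kappa .
\end{equation}
Moreover $\|X_j(t)-j\ell_N\|_2\le C\sqrt{|j|+t}$ for $j\in\Z$ and $t\ge0$.
\end{lemma}

\begin{proof}
The first identity says that $|\nabla\hat\phi_k|=1$. For the second bound, let $F=\langle w,\phi\rangle$, which has mean zero by cyclic invariance. Let $b=\int_0^\infty\nabla P_tF\,dt$. For fixed $N$ this vector field is bounded, and $\langle F,(-\cL)^{-1}F\rangle=\frac12\E|b|^2$. Let $\zeta$ be the bounded stationary solution of $\dot\zeta=-A\zeta+b(\phi(t))$ with $\sum_j\zeta_j=0$. Duhamel's formula and Lemma \ref{lem:smp}(i) give
\[
\langle w,\E\zeta\rangle=\int_0^\infty\E\langle\nabla P_tF,b\rangle\,dt=\E|b|^2 .
\]
On the other hand $\E\Gamma_0(\zeta)=\E|b|^2$ by \eqref{square}. Since $w$ is an eigenvector of the discrete Laplacian, the Cauchy--Schwarz inequality gives
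\[
|\e^{\ii\kappa}-1|^2\langle w,\E\zeta\rangle^2\le\sum_j|\E(\zeta_{j+1}-\zeta_j)|^2\le\E\Big[\frac1{v''(r_0)}\Big]\,\E\Gamma_0(\zeta).
\]
Hence $\E|b|^2\le C\kappa^{-2}$. Applied to the real and imaginary parts of $\hat\phi_k$, this proves the second bound. The third follows from the first two by Cauchy--Schwarz.

For the fourth, integration by parts gives $\E\langle w,\nabla u\rangle^2=\frac12\E\langle w,Aw\rangle$. Now use \eqref{square} with $\xi=\e^{-\kappa t}w$ and $T\to\infty$, and recall that $\sum_dd^2\,\E v''(R_{0,d})\le C$.

Finally, cyclic invariance gives
\begin{equation}\label{increment}
\E|\phi_j-\phi_0|^2=\frac1N\sum_{k\in I_N\setminus\{0\}}|\e^{\ii\kappa j}-1|^2\,\E|\hat\phi_k|^2\le C|j|,
\end{equation}
and the spectral theorem gives $\E|\phi_j(t)-\phi_j(0)|^2=2\langle\phi_j,(1-P_t)\phi_j\rangle\le t$.
\end{proof}

\begin{lemma}\label{lem:high}
If $1\le M<N/2$ and $F$ is Lipschitz, then
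\[
\big\|F-\E[F\mid\hat\phi_1,\dots,\hat\phi_M]\big\|_2^2\le CNM^{-1/2}\|\nabla F\|_\infty^2 .
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto the Fourier modes with $|k|>M$. Put $\Theta=N^{-1}\sum_j1/v''(r_j)$ and $T=NM^{-1/2}$. For any vector $\xi$,
\[
|\e^{\ii\kappa}-1|^2|\hat\xi_k|^2\le\frac1N\Big(\sum_j|\xi_{j+1}-\xi_j|\Big)^2\le\Theta\,\langle\xi,\nabla^2V\xi\rangle .
\]
Summing over $|k|>M$ gives $|\Pi\xi|^2\le CT^2\Theta\langle\xi,\nabla^2V\xi\rangle$. If $w=\Pi w$ and $\xi=Uw$, then
\[
|w|\le\int_0^T\big(|\dot\xi|+T^{-1}|\Pi\xi|\big)dt\le C\int_0^T(1+\Theta)^{1/2}\,\Gamma_t(\xi)^{1/2}dt .
\]
By \eqref{lower}, it follows that $|w|^2\le\beta(\phi)\langle w,A(\phi)w\rangle$, where $\beta(\phi)=C\,\E_\phi\int_0^T(1+\Theta)dt$. By stationarity $\E\beta\le CT$.

The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL76} states that $\Var F\le\E\langle\nabla F,(\nabla^2G)^{-1}\nabla F\rangle$ under a density $\e^{-G}$ with $\nabla^2G>0$ on a convex set. We apply it to the conditional laws of $\mu$ given $\hat\phi_1,\dots,\hat\phi_M$ and obtain the bound $\frac12\E[\beta|\nabla F|^2]$.
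\end{proof}

\subsection{The thermodynamic limit}
The next proposition is our counterpart of the stability estimates of \cite{JT}. A superscript $N$ indicates the ring with parameters $(N,\ell_N)$.

\begin{proposition}\label{prop:local}
For each $\ell>0$ there is a positive $\cF_0$-measurable random variable $r^\infty$ such that, whenever $\ell_N\to\ell$, we have $r^N_j\to r^\infty\circ\theta_{j,0}$ in $L^q$ for all $j\in\Z$ and $q<\infty$.
\end{proposition}

\begin{proof}
\textit{Step 1 - Coupling two rings:} Fix $n\ge1$ and let $N\ge8n$. We compare the ring $(N,\ell_N)$ with the ring $(4n,\ell)$, whose variables carry a tilde. The symbol $\Delta$ denotes the difference between the two. The labels $|j|\le n$ are driven by the same Brownian motions in both rings. For these labels,
\[
d\Delta X_j=-\Delta Y_j\,dt,\qquad d\Delta Y_j=-\sum_{d\ge1}\big(\Delta v'(R_{j-d,d})-\Delta v'(R_{j,d})\big)dt+dM_j ,
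\]
with $M_j$ a martingale. Put $\delta=|\ell_N-\ell|+n^{-1/2}$. By Lemma \ref{lem:modes},
\begin{equation}\label{sublin}
\|\Delta X_j(t)\|_2\le C\delta\,(n+|j|),\qquad j\in\Z,\quad0\le t\le n .
\end{equation}

\textit{Step 2 - Computing $d\sum_j\eta_j\Delta X_j\Delta Y_j$:} Let $\eta_j=(1-|j|/n)_+$, so that $\sum_j\eta_j=n$. The product rule and summation by parts give
\begin{multline*}
-\E\sum_j\eta_j\Delta X_j\Delta Y_j\Big|_0^n=\E\int_0^n\sum_j\eta_j\Big(|\Delta Y_j|^2+\sum_d\Delta R_{j,d}\,\Delta v'(R_{j,d})\Big)dt\\
+\E\int_0^n\sum_{j,d}(\eta_{j+d}-\eta_j)\,\Delta X_{j+d}\,\Delta v'(R_{j,d})\,dt .
\end{multline*}
The left side is $O(\delta n^2)$ by \eqref{sublin}. In the last term, only indices with $|j+d|\le n+d$ contribute, and $\sum_j|\eta_{j+d}-\eta_j|\le2\min(n,d)$. By Lemma \ref{lem:apriori}, its absolute value is at most
\[
C\delta n\sum_d\min(n,d)(n+d)\,d^{-p-1}\le C\delta n^2 .
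\]

\textit{Step 3 - Using monotonicity:} Every term $\Delta R_{j,d}\,\Delta v'(R_{j,d})$ is nonnegative. We keep those with $d=1$. By stationarity in time, $\sum_j\eta_j\E[\Delta r_j\,\Delta v'(r_j)]\le C\delta n$. By \eqref{vbounds},
\[
|\Delta r_j|^2\le C(1+r^N_j+\wt r_j)^{p_1+2}\,\Delta r_j\,\Delta v'(r_j).
\]
The Cauchy--Schwarz inequality therefore gives $n^{-1}\sum_j\eta_j\E|\Delta r_j|\le C\sqrt\delta$.

For $|j|\le n$ we have $r_j^N\circ\theta^N_{-j,0}=r_0^N$ and $\wt r_j\circ\theta^N_{-j,0}=\wt r_j\circ\theta_{-j,0}$. Hence
\[
\E\Big|r_0^N-\frac1n\sum_j\eta_j\,\wt r_j\circ\theta_{-j,0}\Big|\le C\big(|\ell_N-\ell|+n^{-1/2}\big)^{1/2}.
\]
The average on the left depends only on $n$ and $\ell$. So $r_0^N$ is Cauchy in $L^1$, and its limit depends only on $\ell$. Lemma \ref{lem:apriori}(ii) and \eqref{shiftconv} complete the proof.
\end{proof}

\subsection{The cell problem}
Define the limiting conductances
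\[
a_d=v''\Big(\sum_{l=0}^{d-1}r^\infty\circ\theta_{l,0}\Big).
\]
Then $v''(R^N_{0,d})\to a_d$ in every $L^q$, $\E a_d\le Cd^{-p-2}$, and $1/a_1$ has all moments.

For integrable random variables, write $Df=f'$ if $f\circ\theta_{0,t}-f=\int_0^tf'\circ\theta_{0,s}\,ds$ for all $t\ge0$. Call a pair of $\cF_0$-measurable variables $(g,h)\in L^1\times L^2$ \emph{admissible} if $Dg=h\circ\theta_{1,0}-h$. Such a pair is the space-time gradient of an adapted field. Set
\[
\cQ(g,h)=\E\Big[|h|^2+\sum_{d\ge1}a_d\Big|\sum_{l=0}^{d-1}g\circ\theta_{l,0}\Big|^2\Big],\qquad c_*^2=\inf\{\cQ(g,h):(g,h)\text{ admissible},\ \E g=1\}.
\]
We have $0<1/\E[1/a_1]\le c_*^2\le\sum_dd^2\E a_d<\infty$. Subtracting a constant from $h$ preserves admissibility. Thus every admissible pair, real or complex, satisfies
\begin{equation}\label{cellbound}
\cQ(g,h)\ge|\E h|^2+c_*^2|\E g|^2 .
\end{equation}
A \emph{local corrector} is a bounded, real, $\cF_0$-measurable variable $\chi$ which depends on finitely many $W_l$ and has $D\chi\in L^2$.

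\begin{lemma}\label{lem:corrector}
The number $c_*^2$ is the infimum of $\cQ(1+\chi\circ\theta_{1,0}-\chi,\,D\chi)$ over local correctors $\chi$.
\end{lemma}

\begin{proof}
These pairs are admissible. Conversely, let $(g,h)$ be real and admissible, with $\E g=1$, $\E h=0$ and $\cQ(g,h)<\infty$. Write $g_j=g\circ\theta_{j,0}$, $h_j=h\circ\theta_{j,0}$ and $G_d=\sum_{l=0}^{d-1}(g_l-1)$. Given $n$, define $(\Psi_j)_{j\in\Z}$ by
\[
\Psi_{j+1}-\Psi_j=g_j-1,\qquad\sum_{j=1}^n\Psi_j=0 .
\]
Then $D\Psi_j=h_j-\bar h$, where $\bar h=n^{-1}\sum_{l=1}^nh_l$. By the mean ergodic theorem, $\|\bar h\|_2\to0$ and $\max_{0\le j\le n}\E|\Psi_j|=o(n)$ as $n\to\infty$.

Let $b_j=\min(j,n-j)_+$, and let $\zeta_j$ be the point of $[-b_j,b_j]$ nearest to $\Psi_j$. The average of $\mathbb P(|\Psi_j|\ge b_j)$ over $0\le j\le n$ tends to zero. Put $\chi=n^{-1}\sum_j\zeta_j\circ\theta_{-j,0}$. This variable is bounded and $\cF_0$-measurable, and
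\[
\chi\circ\theta_{d,0}-\chi=\frac1n\sum_j(\zeta_{j+d}-\zeta_j)\circ\theta_{-j,0},\qquad D\chi=\frac1n\sum_j\big(1_{\{|\Psi_j|<b_j\}}(h_j-\bar h)\big)\circ\theta_{-j,0}.
\]
The second formula shows that $D\chi\to h$ in $L^2$. The first sum has at most $2n$ nonzero terms. Each is bounded by $|G_d|+d$, and equals $G_d$ if no truncation occurs. So $\chi\circ\theta_{d,0}-\chi\to G_d$ in probability, with the bound $2(|G_d|+d)$. By dominated convergence the energies converge to $\cQ(g,h)$.

Finally, replace $\chi$ by $\E[\chi\mid W_l,\ |l|\le n']$. This conditional expectation preserves boundedness and $\cF_0$-measurability, and it commutes with $D$. The energies converge as $n'\to\infty$, by martingale convergence and dominated convergence.
\end{proof}

The matching lower bound is a form of two-scale convergence in the mean \cite{BMW}. The point is that adaptedness survives weak limits.

\begin{lemma}\label{lem:lsc}
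Let $\kappa_N\to0$. Let $a_d^N\ge0$ converge to $a_d$ in $L^2$ for each $d$, with $1/a_1^N$ bounded in $L^3$. Let $g^N,h^N$ be $\cF_0$-measurable. Suppose that
\[
\cQ_N:=\E\Big[|h^N|^2+\sum_da_d^N\Big|\sum_{l=0}^{d-1}\e^{\ii\kappa_Nl}g^N\circ\theta^N_{l,0}\Big|^2\Big]
\]
is bounded and that, for every $t\ge0$,
\begin{equation}\label{compat}
g^N\circ\theta_{0,t}-g^N-\int_0^t\big(h^N\circ\theta^N_{1,s}-h^N\circ\theta_{0,s}\big)ds\to0\quad\text{in }L^1 .
\end{equation}
Then $\liminf\big(\cQ_N-|\E h^N|^2-c_*^2|\E g^N|^2\big)\ge0$.
\end{lemma}

\begin{proof}
H\"older's inequality gives $\|g^N\|_{3/2}^2\le\|1/a_1^N\|_3\,\cQ_N$. Along a subsequence realizing the lower limit, we may thus assume that $g^N\to g$ weakly in $L^{3/2}$ and $h^N\to h$ weakly in $L^2$. The pair $(g,h)$ is admissible by \eqref{shiftconv} and \eqref{compat}. Since $(a^N_d)^{1/2}\to a_d^{1/2}$ in $L^3$,
\[
(a_d^N)^{1/2}\sum_{l=0}^{d-1}\e^{\ii\kappa_Nl}g^N\circ\theta^N_{l,0}\ \longrightarrow\ a_d^{1/2}\sum_{l=0}^{d-1}g\circ\theta_{l,0}
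\]
weakly in $L^1$. The sequence is bounded in $L^2$, so it converges weakly there too. Hence $\liminf\cQ_N\ge\cQ(g,h)$, and we conclude by \eqref{cellbound}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eos}}
\textit{Step 1 - Applying the maximum principle:} In this proof we write $\zeta_d=\zeta\circ\theta^N_{d,0}$ and $R_d=R_{0,d}$. Let $\zeta$ be bounded and $\cF_0$-measurable, with $D\zeta\in L^2$. The expectation of $(\zeta\circ\theta_{0,t})Y_0(t)$ is constant in $t$. So \eqref{pont} and cyclic invariance give
\begin{equation}\label{EL}
\E\Big[-Y_0\,D\zeta+\sum_dv'(R_d)(\zeta_d-\zeta)\Big]=0 .
\end{equation}

\textit{Step 2 - Comparing two densities:} Take a second ring with the same $N$ and with spacing $\wt\ell_N=\ell_N+\varepsilon$, where $\varepsilon\ne0$. Put $\chi=(\wt\phi_0-\phi_0)/\varepsilon$. The noise cancels in the difference, so
\[
\wt Y_0-Y_0=-\varepsilon D\chi,\qquad\wt R_d-R_d=\varepsilon(d+\chi_d-\chi).
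\]
Define $\tau_N(\ell_N)=\sum_dd\,\E v'(R_d)$. Since $e_N(\ell_N)=\E[\frac12Y_0^2+\sum_dv(R_d)]$, convexity and \eqref{EL} with $\zeta=\chi$ give $e_N(\wt\ell_N)-e_N(\ell_N)\ge\varepsilon\tau_N(\ell_N)$. Thus $e_N$ is convex and $\tau_N$ is a subgradient.

Let $a_d^N=\int_0^1v''(R_d+s(\wt R_d-R_d))ds$. Subtracting the two versions of \eqref{EL}, we find
\[
\E\Big[D\chi\,D\zeta+\sum_da_d^N(d+\chi_d-\chi)(\zeta_d-\zeta)\Big]=0 .
\]
Hence $\chi$ minimizes $\zeta\mapsto\E[(D\zeta)^2+\sum_da_d^N(d+\zeta_d-\zeta)^2]$. The minimum equals
\begin{equation}\label{quotient}
\E\sum_dd\,a_d^N(d+\chi_d-\chi)=\frac{\tau_N(\wt\ell_N)-\tau_N(\ell_N)}{\wt\ell_N-\ell_N}.
\end{equation}

\textit{Step 3 - Passing to the limit:} Suppose that $\ell_N$ and $\wt\ell_N$ both tend to $\ell$. By \eqref{vbounds} and Lemma \ref{lem:apriori}, $\|a_d^N\|_q\le C_qd^{-p-2}$ and $\|1/a_1^N\|_q\le C_q$. By Proposition \ref{prop:local}, $a_d^N\to a_d$ in every $L^q$. Testing with local correctors shows that the upper limit of \eqref{quotient} is at most $c_*^2(\ell)$. Lemma \ref{lem:lsc}, with $\kappa_N=0$, $g^N=1+\chi_1-\chi$ and $h^N=D\chi$, gives the reverse bound. So \eqref{quotient} tends to $c_*^2(\ell)$ along all such pairs of sequences.

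By Proposition \ref{prop:local}, the functions $\tau_N$ converge pointwise, and locally boundedly, to a function $\tau$. By the previous paragraph, $(\tau(\ell')-\tau(\ell''))/(\ell'-\ell'')\to c_*^2(\ell)$ as $\ell',\ell''\to\ell$. Since this holds at every $\ell$, the function $\tau$ is $C^1$ and $\tau'=c_*^2$.

Finally, $e_N(\ell')-e_N(\ell)=\int_\ell^{\ell'}\tau_N$, and $\sup_Ne_N(\ell')\to0$ as $\ell'\to\infty$ by Lemma \ref{lem:apriori}(i). So $e_N$ converges locally uniformly to a function $e$ with $e'=\tau$. This proves the theorem, and shows that $c_*=c$. \qed

\subsection{Proof of Theorem \ref{thm:sound}}
\textit{Step 1 - The linearized system:} Let $\xi(t)=U_t\xi(0)$ with $\xi_j(0)=\e^{\ii\kappa j}$. By equivariance,
\begin{equation}\label{bloch}
\xi_{j+l}(t)=\e^{\ii\kappa l}\,\xi_j(t)\circ\theta^N_{l,0}.
\end{equation}
We compute the Dirichlet form of $\hat\phi_k$ against $P_{t/\kappa}\hat\phi_k$ by Lemma \ref{lem:smp}(i). This gives
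\begin{equation}\label{laplace}
z_N(t):=\int\e^{-\omega t/\kappa}\,2\omega\,\nu_k(d\omega)=\E\,\xi_0(t/\kappa).
\end{equation}
Define $\cI(\xi)=(N\kappa)^{-1}\E\int_0^\infty\Gamma_t(\xi)dt$. By \eqref{lower} and \eqref{square}, we have $\cI(\xi)\le\cI(\wt\xi)$ for every bounded adapted $\wt\xi$ with $\wt\xi(0)=\xi(0)$ which tends to zero uniformly as $t\to\infty$.

\textit{Step 2 - The upper bound:} Let $f(t)=\e^{-ct}$, let $b\in C_c^\infty(0,\infty)$ be real, and let $\chi$ be a local corrector. Take
\[
\wt\xi_j(t)=\e^{\ii\kappa j}\big(f(\kappa t)+\ii\kappa\,b(\kappa t)\,\chi\circ\theta^N_{j,t}\big).
\]
Then $|\wt\xi_d-\wt\xi_0|\le C_\chi\kappa d\,(f+|b|)(\kappa t)$. By Proposition \ref{prop:local} and dominated convergence,
\[
\cI(\wt\xi)\to\int_0^\infty\Big(\dot f^2+\E\Big[b^2(D\chi)^2+\sum_da_d\big(fd+b\,(\chi\circ\theta_{d,0}-\chi)\big)^2\Big]\Big)dt .
\]
Let $b\to f$ in $L^2$, and then optimize over $\chi$ using Lemma \ref{lem:corrector}. We obtain
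\begin{equation}\label{limsup}
\limsup\cI(\xi)\le\int_0^\infty(\dot f^2+c^2f^2)dt=c .
\end{equation}

\textit{Step 3 - The lower bound:} We have $z_N(0)=1$ and $\int\dot z_N^2\le\cI(\xi)$. Along a subsequence, $z_N\to z$ locally uniformly and $\dot z_N\to\dot z$ weakly in $L^2$. Fix a bounded interval $I\subset(0,\infty)$ and define
\[
\cM Z=\frac1{|I|}\int_IZ(t/\kappa)\circ\theta_{0,-t/\kappa}\,dt,\qquad g^N=\cM\Big(\frac{\xi_1-\xi_0}\kappa\Big),\qquad h^N=\cM\Big(\frac{\dot\xi_0}\kappa\Big).
\]
These variables are $\cF_0$-measurable because $\xi$ is adapted. We apply Lemma \ref{lem:lsc} with $a_d^N=v''(R^N_{0,d})$. By \eqref{bloch},
\[
\sum_{l=0}^{d-1}\e^{\ii\kappa l}g^N\circ\theta^N_{l,0}=\cM\Big(\frac{\xi_d-\xi_0}\kappa\Big).
\]
Jensen's inequality then gives $|I|\,\cQ_N\le\cI_I$, where $\cI_I$ is the part of $\cI(\xi)$ coming from times in $I/\kappa$.

To check \eqref{compat}, let $Z$ be $(\xi_1-\xi_0)/\kappa$ or $\dot\xi_j/\kappa$. Then $\int_0^\infty\|Z(t/\kappa)\|_1^2dt\le C\cI(\xi)$. The variables $(\cM Z)\circ\theta_{0,s}$ and $\cM(Z(\cdot+s))$ differ only by integrals over two intervals of length $\kappa s$. Their difference is therefore $O(\sqrt{\kappa s})$ in $L^1$. Now apply $\kappa^{-1}\cM$ to the identity
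\[
(\xi_1-\xi_0)(\cdot+t)-(\xi_1-\xi_0)=\int_0^t(\dot\xi_1-\dot\xi_0)(\cdot+s)\,ds .
\]
Using \eqref{bloch} and $\e^{\ii\kappa}\to1$, we get \eqref{compat}.

Since $\E g^N\to\ii|I|^{-1}\int_Iz$ and $\E h^N\to|I|^{-1}\int_I\dot z$, the lemma yields
\[
\liminf\cI_I\ge\frac1{|I|}\Big(\int_I\dot z\Big)^2+\frac{c^2}{|I|}\Big(\int_Iz\Big)^2 .
\]
Sum over finitely many disjoint intervals, refine the partition, and use \eqref{limsup}. This gives $\int_0^\infty(\dot z^2+c^2z^2)\le c$. As $z(0)=1$, the last inequality says that $\int_0^\infty(\dot z+cz)^2\le0$. Hence $z(t)=\e^{-ct}$.

By \eqref{laplace}, the first measure in the theorem converges to $\delta_c$. The second has density $c\kappa/\omega$ with respect to the first. By \eqref{sumrules} this density is bounded in $L^2$, hence uniformly integrable. So the second measure converges to $\delta_c$ as well. \qed

\subsection{Proof of Theorem \ref{thm:main}}
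Let $y_1,\dots,y_{N-1}$ be the coordinates of $\phi/\sqrt N$ in the real orthonormal Fourier basis, so that $y_{2k-1}+\ii y_{2k}=\sqrt{2/N}\,\hat\phi_k$ for $k<N/2$. In this subsection gradients and distances refer to $y$. The operator $\mathsf H=-N\cL$ on $L^2(\mu)$ is unitarily equivalent to $N(H-E_0)$, and its form is $\frac12\E|\nabla F|^2$. Put
\[
T_t=\e^{-t\mathsf H},\qquad\|F\|_+^2=\E|F|^2+\tfrac12\E|\nabla F|^2,\qquad\omega_{2k-1}=\omega_{2k}=2\pi ck .
\]
Let $\gamma$ be the product of the centered Gaussian laws with variances $1/(2\omega_a)$, and let
\[
\cN=\sum_a\big(-\tfrac12\partial_a^2+\omega_ay_a\partial_a\big).
\]
Let $h_m$ be the normalized Wick product of $\prod_{k\ge1}(y_{2k-1}+\ii y_{2k})^{m_k}(y_{2k-1}-\ii y_{2k})^{m_{-k}}$. These complex Hermite polynomials form an orthonormal basis of $L^2(\gamma)$, and
\begin{equation}\label{hermite}
\cN h_m=\omega(m)h_m,\quad\omega(m)=2\pi c\sum_k|k|m_k,\qquad h_m\circ S=\e^{-2\pi\ii\sum_kkm_k/N}h_m .
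\end{equation}
Only finitely many $m$ have $\omega(m)$ below a given bound.

\begin{proposition}\label{prop:quasi}
The mixed moments of $(y_a)$ under $\mu$ converge to those of $\gamma$. For each $m$, the spectral measure of $\mathsf H$ at $h_m$ converges weakly to $\delta_{\omega(m)}$.
\end{proposition}

\begin{proof}
The passage from approximate eigenfunctions to Gaussian laws is in the spirit of \cite{Meckes}. Theorem \ref{thm:sound} with $k$ fixed gives $\|(1+\mathsf H)^{-1/2}(\mathsf H-\omega_a)y_a\|_2\to0$. Equivalently, uniformly in $F$,
\begin{equation}\label{stein}
\tfrac12\E\,\partial_aF-\omega_a\E[y_aF]=o(1)\|F\|_+ .
\end{equation}
Each $y_a$ is log-concave with bounded variance, so all its moments are bounded. Taking monomials for $F$ gives, in the limit, the recursion which determines the moments of $\gamma$.

Let $f$ be a $C_c^\infty$ function of finitely many coordinates. Apply \eqref{stein} to $F\partial_af$ and sum over $a$. This gives
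\[
\tfrac12\E[\nabla f\cdot\nabla F]-\E[F\,\cN f]=o(1)\|F\|_+ .
\]
The same holds for polynomials $f$, because the moment bounds make cutoff errors small uniformly in $N$. Thus $\|(1+\mathsf H)^{-1/2}(\mathsf H-\omega(m))h_m\|_2\to0$, while $\|h_m\|_2\to1$.
\end{proof}

It remains to exclude other states. Lemma \ref{lem:smp}(i) gives $|\nabla T_tf|\le T_t|\nabla f|$. We use two standard consequences of this bound \cite{Led,BGL}:
\begin{equation}\label{ledoux}
\|\nabla T_tf\|_\infty\le t^{-1/2}\|f\|_\infty,\qquad2\big(\mu(B)-\|T_{t/2}1_B\|_2^2\big)\le\sqrt t\,\mu^+(B).
\end{equation}
Here $\mu^+(B)$ is the Minkowski boundary measure of a Borel set $B$.

\begin{lemma}\label{lem:bounded}
Let $f_N$ be uniformly bounded, and suppose that $\langle h_m,f_N\rangle\to\beta_m$ for all $m$. Then $\|T_tf_N\|_2^2\to\sum_m\e^{-2t\omega(m)}|\beta_m|^2$ for every $t>0$.
\end{lemma}

\begin{proof}
The functions $F_N=T_tf_N$ are uniformly bounded and uniformly Lipschitz. By Proposition \ref{prop:quasi}, $\langle h_m,F_N\rangle\to\e^{-t\omega(m)}\beta_m$. Fix $M$. Let $\varrho_N$ be the density of $(y_1,\dots,y_{2M})$ and put $g_N=\E[F_N\mid y_1,\dots,y_{2M}]$. Since $\psi\in H_0^1(\cD)$, for $a\le2M$ we have
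\[
\|\partial_a(g_N\varrho_N)\|_{L^1(\R^{2M})}\le\E|\partial_aF_N|+2\E|F_N\partial_au| .
\]
The right side is bounded, by the last estimate in \eqref{sumrules}. The same argument applies to $\varrho_N$ itself.

By Rellich's theorem and tightness, along a subsequence $\varrho_N\to\varrho$ and $g_N\varrho_N\to g\varrho$, in $L^1$ and almost everywhere. Here $\varrho$ is the marginal density of $\gamma$ and $g$ is bounded. The moment bounds identify the Hermite coefficients of $g$ as $\e^{-t\omega(m)}\beta_m$. Hence
\[
\|g_N\|_2^2\to\int|g|^2\varrho=\sum_{m:\ m_k=0\text{ for }|k|>M}\e^{-2t\omega(m)}|\beta_m|^2 .
\]
By Lemma \ref{lem:high}, $0\le\|F_N\|_2^2-\|g_N\|_2^2\le CM^{-1/2}\|\nabla F_N\|_\infty^2$. Now let $M\to\infty$.
\end{proof}

Lemma \ref{lem:bounded} does not detect states carried by very unlikely configurations, such as those with a large hole. To rule these out we use the following theorem \cite[Theorem 1.8 and Section 6]{Mil}. For an absolutely continuous log-concave probability measure $\mu$ on a Euclidean space, the isoperimetric profile $\delta\mapsto\inf\{\mu^+(B):\mu(B)=\delta\}$ is concave on $(0,1)$.

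\begin{lemma}\label{lem:small}
For every $R>0$ there is $\delta>0$ such that, for all large $N$, each locally Lipschitz $f\in L^2(\mu)$ with $\mu(f\ne0)\le\delta$ satisfies $\E|f|^2\le4R^{-2}\,\E|\nabla f|^2$.
\end{lemma}

\begin{proof}
We claim that, if $\delta$ is small, then for large $N$ we have $\mu^+(B)\ge R\delta$ whenever $\mu(B)=\delta$. Suppose that this fails for sets $B_N$ along a subsequence, and put $t=R^{-2}$. Then $\|T_{t/2}1_{B_N}\|_2^2\ge\delta/2$ by \eqref{ledoux}.

Pass to a further subsequence along which $\langle h_m,1_{B_N}\rangle\to\beta_m$ for all $m$. Bessel's inequality gives $\sum_m|\beta_m|^2\le\delta$, and H\"older's inequality gives $|\beta_m|\le\|h_m\|_{L^4(\gamma)}\delta^{3/4}$. Only finitely many $m$ have $\e^{-t\omega(m)}>1/4$. So Lemma \ref{lem:bounded} yields $\delta/2\le\delta/4+C_R\delta^{3/2}$. This is false for small $\delta$, and the claim follows.

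By concavity of the profile, $\mu^+(B)\ge R\mu(B)$ whenever $\mu(B)\le\delta$. The co-area inequality now gives $R\,\E|f|^2\le\E\big|\nabla|f|^2\big|\le2\|f\|_2\|\nabla f\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\lambda>0$ different from all $\omega(m)$, and let $\mathcal V_N$ be the spectral subspace of $\mathsf H$ for $[0,\lambda]$. By Proposition \ref{prop:quasi}, the projections onto $\mathcal V_N$ of the $h_m$ with $\omega(m)<\lambda$ are asymptotically orthonormal, and the projection of each other $h_m$ tends to zero. We show that the former span $\mathcal V_N$ for large $N$.

If not, then along a subsequence there are unit vectors $F_N\in\mathcal V_N$ with $\langle h_m,F_N\rangle\to0$ for all $m$. Take $R$ and $\delta$ as in Lemma \ref{lem:small}, and set $f_N=F_N\min(1,\delta^{-1/2}/|F_N|)$. The function $|F_N-f_N|=(|F_N|-\delta^{-1/2})_+$ is nonzero on a set of measure at most $\delta$. Therefore
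\[
\|F_N-f_N\|_2\le\varepsilon:=\sqrt{8\lambda}/R .
\]
Along a further subsequence $\langle h_m,f_N\rangle\to\beta_m$, and $\sum_m|\beta_m|^2\le\varepsilon^2$ by Bessel's inequality. Lemma \ref{lem:bounded} gives $\limsup\|T_1f_N\|_2\le\varepsilon$. Hence
\[
\e^{-\lambda}\le\limsup\|T_1F_N\|_2\le2\varepsilon,
\]
which is impossible for large $R$.

The spectral projections of $\mathsf H$ commute with $S$. By Proposition \ref{prop:quasi}, \eqref{hermite} and the dimension count just made, $\mathcal V_N$ therefore has an orthonormal basis of joint eigenvectors indexed by $\{m:\omega(m)<\lambda\}$. The eigenvalue of $\mathsf H$ is $\omega(m)+o(1)$, and that of $S$ is exactly $\e^{-2\pi\ii\sum_kkm_k/N}$.

By \eqref{sector}, the vector $m$ occurs precisely in the momentum sectors $n=JN+\sum_kkm_k$, $J\in\Z$. Its energy there is
\[
E_0+\frac{\omega(m)+o(1)}N+\frac{2\pi^2n^2}{NL^2}.
\]
Only boundedly many $J$ give an energy below $E_0+2\pi c_s\Lambda/L$. Since $c_s=c\ell$ and $K=\pi\rho/c_s$, the last display is \eqref{haldane} for each fixed $J$. Choosing $\lambda>2\pi c\Lambda$ completes the proof.
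\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $0<k<N$, Taylor's formula gives
\[
\sum_j\e^{2\pi\ii kx_j/L}=\e^{2\pi\ii k\bar x/L}\Big(\frac{2\pi\ii k}{\ell_N}\frac{\hat\phi_k}{\sqrt N}+O\big(k^2|\phi|^2/L^2\big)\Big).
\]
Each $\phi_j$ is log-concave, and its variance is at most $C\log N$ by \eqref{sumrules}. So for fixed $k$ the error tends to zero in every $L^q$. The first assertion now follows from Proposition \ref{prop:quasi}. The independent phases do not change the rotation-invariant limit, whose variance is $(2\pi k\rho)^2/(4\pi ck)=Kk$.

For the second assertion we use \eqref{increment}. The quantity $|\kappa|\,\E|\hat\phi_k|^2$ is bounded by \eqref{sumrules}, and tends to $1/(2c)$ as $\kappa\to0$ by Theorem \ref{thm:sound}. Modes with $|\kappa|$ bounded below contribute $O(1)$, and
\[
\frac1N\sum_{k\in I_N\setminus\{0\}}\frac{|\e^{\ii\kappa j}-1|^2}{|\kappa|}=\frac2\pi\log j+O(1),\qquad1\le j\le N/2 .
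\]
Hence $\Var(x_j-x_0)\sim(\pi c)^{-1}\log j$. Finally, $\rho^2/(\pi c)=K/\pi^2$.
\end{proof}

\section{Spinless fermions}\label{sec:fermi}
We keep $E_0$, $c_s$ and $K$ for the quantities defined above.

\begin{theorem}
Theorem \ref{thm:main} holds for the operator \eqref{ham} on antisymmetric wave functions, with $J\in\Z$ when $N$ is odd and $J\in\Z+\frac12$ when $N$ is even.
\end{theorem}

\begin{proof}
An antisymmetric wave function is multiplied by $(-1)^{N-1}$ under cyclic relabelling. So \eqref{sector} holds with the condition $f\circ S=(-1)^{N-1}\e^{-2\pi\ii n/N}f$ and with the same operator $H$. For odd $N$ nothing changes. For even $N$, the vector $m$ occurs in the sectors $n\equiv N/2+\sum_kkm_k$ modulo $N$, and the last paragraph of the proof of Theorem \ref{thm:main} applies.
\end{proof}

\appendix
\section{A priori estimates for the ground state}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
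The ground state is smooth and positive in $\cD$. It is log-concave because $\cD$ and $V$ are convex \cite[Theorem 6.1]{BL76}. Since $V\ge0$, it is bounded by $\e^{E_0}$ times its image under the Dirichlet heat semigroup of $\cD$ at time one. So it is bounded and tends to zero at the boundary.

It is convenient to work on the set $\mathcal O_N\simeq(\R/L\Z)\times\cD$ of $N$ labelled points in cyclic order. On this set the bottom of the spectrum of \eqref{ham} is $E_0=E_0(N,L)$, with eigenfunction $\psi$. For bounded Lipschitz $F$ we have the ground state representation
\begin{equation}\label{gsr}
\langle F\psi,(H-E_0)F\psi\rangle=\tfrac12\E|\nabla F|^2 .
\end{equation}

\textit{Step 1 - Energy and positive moments:} A product of bump functions, confining $x_j$ to within $\ell/4$ of $j\ell$, proves (i). The gap $r_j$ is positive and log-concave, and its mean is $\ell_N$ by cyclic invariance. Hence $\E r_j^n\le n!\,\ell_N^n$. The Paley--Zygmund inequality then gives $\mu(r_0\ge\ell_N/2)\ge1/8$.

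\textit{Step 2 - Inserting a particle:} We claim that $E_0(N+1,L)\le E_0(N,L)+C$ for $N\ge3$. Let $f$ be a smooth cutoff which vanishes below $\ell_N/4$ and equals one above $\ell_N/2$. Let $b$ be an $L^2$-normalized bump supported in $(\ell_N/16,\ell_N/8)$. Take the trial function $\psi(x)f(r_0)b(z-x_0)$, where $z$ is the position of the new particle. With $\psi$ normalized on $\mathcal O_N$, its squared norm is at least $1/8$.

By \eqref{gsr}, its energy exceeds $E_0(N,L)$ times its squared norm by at most a constant plus the interaction of the new particle. On its support, $|z-x_j|\ge|x_0-x_j|/2$ for $j\ne0$. By \eqref{vbounds}, the interaction is thus at most $C+C\sum_{j\ne0}v(|x_j-x_0|)$. The expectation of this quantity is at most $C+C\,\E V/N\le C$, which proves the claim.

\textit{Step 3 - Negative moments:} Discard the kinetic energy of particle $1$ and all of its interactions except $v(r_0)$. Fixing $x_1$ and using the variational principle for the other particles gives the form inequality
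\[
H\ge E_0(N-1,L)+v(r_0).
\]
Together with Step 2 and \eqref{gsr}, this yields $\E[v(r_0)F^2]\le\frac12\E|\nabla F|^2+C\,\E F^2$. Taking $F=(r_0+\varepsilon)^{-n}$, we find
\[
\E\big[\big(v(r_0)-n^2r_0^{-2}-C\big)(r_0+\varepsilon)^{-2n}\big]\le0 .
\]
Since $p_0>2$, there is $\delta_n>0$, independent of $N$, such that $v(r)-n^2r^{-2}-C\ge1$ for $r\le\delta_n$. Letting $\varepsilon\to0$ gives $\E r_0^{-2n}\le C_n$. The rest of (ii) follows from \eqref{vbounds} and Jensen's inequality, in the form
\[
R_{j,d}^{-a}\le d^{-a-1}\sum_{l=j}^{j+d-1}r_l^{-a},\qquad a>0 .
\]

\textit{Step 4 - Derivatives at fixed $N$:} Let $\phi\in\cD$, $\delta=\min(1,\min_jr_j)$ and $\varrho=\delta^{p_0/2}/4$. On the ball of radius $\varrho$ about $\phi$, all gaps are at least $\delta/2$. After rescaling this ball to unit size, the potential $\varrho^2(V-E_0)$ is bounded in $C^2$ by a constant $C_N$. Harnack's inequality and the interior Schauder estimates give $|\nabla^n\psi(\phi)|\le C_N\varrho^{-n}\psi(\phi)$ for $n\le3$. So the first three derivatives of $u$ are bounded by powers of $1/\delta$, and (iii) follows from (ii).
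\end{proof}

\end{document}
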